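\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}
\title[Packing dimension of Furstenberg sets]{Explicit and sharp bounds for the packing dimension of planar Furstenberg sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Pd}{\dim_{\mathrm{p}}}
\newcommand{\Bd}{\overline{\dim}\,}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
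\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
A planar set is a Furstenberg $s$-set if, in a positive measure set of directions, it meets some line in a set of Hausdorff dimension at least $s$. Orponen showed in 2016 that for $1/2<s<1$ such sets have packing dimension at least $2s+\epsilon(s)$. Ren and Wang later obtained the bound $(1+3s)/2$, which is optimal for Hausdorff dimension. I show that for $1/2\le s<1$ the packing dimension is at least
\[ \frac{1+3s}{2}+\frac{1-s}{40}, \]
and that for all small $s>0$ its least possible value is exactly $\tfrac12+\sqrt{2s}$. For every $0<s<1$ there are Furstenberg $s$-sets of packing dimension less than $1+s$. The proofs translate the problem into one about sums of sets of scales.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Furstenberg sets}

This paper studies how small the packing dimension $\Pd$ of the following sets can be.

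\begin{definition}
Let $0<s<1$. Call $K\subset\R^2$ a \emph{Furstenberg $s$-set} if, for all $e$ in a subset of $S^1$ of positive length, there is a line $L_e$ with direction $e$ and $\Hd (K\cap L_e)\ge s$. Write $\DD(s)$ for the infimum of $\Pd K$ over all such sets.
\end{definition}

Wolff \cite{Wo} showed that $\Hd K\ge\max\{s+\frac12,2s\}$, and gave examples of Hausdorff dimension $(1+3s)/2$. The work of Katz and Tao \cite{KT} and Bourgain \cite{Bo} gave a small gain at $s=\frac12$. For other values of $s$, the first gains concerned packing dimension. Orponen \cite{Or1} proved that $\DD(s)>2s$ for $\frac12<s<1$, and Shmerkin \cite{Sh} that $\DD(s)>s+\frac12$ for $0<s\le\frac12$. Both results are contained in the next theorem, from \cite{RW}, which builds on \cite{OS1}.

\begin{thm}[Ren--Wang]\label{RW}
Every Furstenberg $s$-set has Hausdorff dimension at least $(1+3s)/2$.
\end{thm}

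This settles the problem for Hausdorff dimension, and it is the best lower bound for $\DD(s)$ that I know of in the literature. Wolff's examples, however, are only small along a sparse sequence of scales. The first result of the paper shows that being small at all scales has a definite cost.

\begin{thm}\label{mainLarge}
Let $\frac12\le s<1$. Every Furstenberg $s$-set $K$ satisfies
\[ \Pd K\ge\frac{1+3s}{2}+\frac{1-s}{40}. \]
\end{thm}

For small $s$, the problem can be solved exactly.

\begin{thm}\label{mainSmall}
There is an absolute constant $s_0>0$ such that
\[ \DD(s)=\tfrac12+\sqrt{2s},\qquad 0<s\le s_0. \]
The infimum is attained by a compact set, and the inequality ``$\le$'' holds for all $0<s<\frac12$.
\end{thm}

The curve $\frac12+\sqrt{2s}$ is tangent at $s=\frac12$ to the trivial upper bound $1+s$. One might therefore hope that $\DD(s)=1+s$ in the range of Theorem \ref{mainLarge}. This is false.

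\begin{thm}\label{mainExample}
For every $0<s<1$ one has $\DD(s)\le 1+s-(3-2\sqrt2)(1-s)$.
\end{thm}

\begin{remark}
For $\frac12\le s<1$, these results say that $\DD(s)=1+s-c(s)(1-s)$ with $0.171\le c(s)\le0.475$. I have not been able to determine $c(s)$. Theorem \ref{mainExample} also shows that the formula of Theorem \ref{mainSmall} fails for $\frac1{10}\le s\le\frac12$. The value of $s_0$ given by the proof is effective but very small, and no lower bound beyond monotonicity is proved here for $s_0<s<\frac12$.

The bound $1+s$ is known when the sets $K\cap L_e$ carry uniformly perfect $s$-Frostman measures, see \cite{OS2,CSWZ}. Fraser \cite{Fr} solved a different problem, in which the hypotheses are also stated in terms of packing dimension.
\end{remark}

\subsection{Outline of the paper}

In Section \ref{s:red}, a Furstenberg set is replaced by a random line $y=ax+b$ with a random point $(x,y)$ on it. Three sets of logarithmic scales are attached to this pair:
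\begin{itemize}
\item $X$, where $x$ branches along the line;
\item $A$, where $a$ branches among the lines through the point;
\item $Z$, where $y$ fails to be uniformly distributed.
\end{itemize}
Theorem \ref{scales} says that $A$ and $Z$ are large if $\Pd K$ is small, and that $A+X$ essentially avoids $Z$.

Section \ref{s:lower} deduces the lower bounds. Here is the source of the number $\sqrt{2s}$. Suppose that $X$ has lower density $s$ and upper density $\bar s$. For small $s$, the sets $A$ and $Z$ turn out to be nearly periodic, and $X$ must extend over a proportion $s/\bar s$ of the first period. This leads to $\Pd K\ge\frac12+\bar s+s/(2\bar s)\ge\frac12+\sqrt{2s}$.

Theorem \ref{scales} is proved in Section \ref{s:scales}. The key step is a finitary version of the commutator argument in the high entropy method of Einsiedler and Katok \cite{EK}. Its conclusion resembles Hochman's inverse theorem \cite{Ho}, and inverse theorems have been applied to nearby projections in \cite{Or2,Wu}. Anisotropic boxes of point-line pairs were used in \cite{CPZ}. Section \ref{s:ex} contains the examples. They are sets with restricted digits, as in \cite{OR}, but the pattern of digits changes slowly with the scale.

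\subsection{Some notation}

Logarithms are in base $2$, and $\Bd$ is upper Minkowski dimension. For $E\subset\R$, I write $|E|$ for its Lebesgue measure, $E[m,n]=|E\cap[m,n]|$ and $E(n)=E[0,n]$. An \emph{elementary set} is a finite union of bounded intervals. The notation $P\lesssim Q$ means $P\le CQ$, where the constant $C$ may change between occurrences.

\section{Reduction to sets of scales}\label{s:red}

In Sections \ref{s:red}--\ref{s:scales}, fix $0<s<s_1<1$, a Furstenberg $s_1$-set $K$, and a number $D>\Pd K$.

\begin{lemma}\label{random}
There are $s_2>s$, $C\ge1$ and random variables $a,b,x\in[0,1)$ such that, with $y=ax+b$:
\begin{itemize}
\item[(i)] the law of $(a,b)$ gives mass at most $C\delta$ to each square of side $\delta$;
\item[(ii)] given $(a,b)$, the law of $x$ gives mass at most $C\delta^{s_2}$ to each interval of length $\delta$;
\item[(iii)] $(x,y)$ lies in a fixed compact set $F$ with $\Bd F<D$.
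\end{itemize}
\end{lemma}

\begin{proof}
Fix $s_2\in(s,s_1)$, and cover $K$ by countably many compact sets $F$ with $\Bd F<D$. For each line $L_e$, one of the sets $F\cap L_e$ carries an $s_2$-Frostman probability measure. The same $F$ and the same Frostman constant work for a set of directions of positive outer length inside a short arc. In suitable affine coordinates, $F\subset[0,\frac12]\times\R$, and these lines have the form $y=ax+b$ with $a,b\in[0,\frac12]$.

Consider all triples $(a,b,\nu)$, where $a,b\in[0,\frac12]$ and $\nu$ is a probability measure on $\{x:(x,ax+b)\in F\}$ obeying (ii). They form a compact set, whose projection to the $(a,b)$-plane has positive length. Pick $(a,b)$ according to a Frostman measure on this projection, and then $x$ according to a Borel selection of $\nu$.
\end{proof}

The lower bounds use nothing about $K$ except the next theorem. It produces a sequence of configurations. The index is suppressed, and $o(1)$ tends to zero along the sequence, uniformly in the variables $n,r,x$.

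\begin{thm}\label{scales}
Let $T\ge1$. There are $\bar s\in[s,1]$ and a sequence of configurations as follows. Each consists of positive numbers $w=o(1)$ and $n_0=o(w)$, and of elementary sets $X,Z\subset[0,T]$ and $A_r\subset[0,r]\setminus Z$, $0<r\le T$. The set $X$ is closed, $0\in X$, and
\begin{itemize}
\item[(S1)] $sn\le X(n)\le(\bar s+o(1))n$ for $n_0\le n\le T$, and $X(1)=\bar s+o(1)$;
\item[(S2)] $\min\{Z(r),|A_r|\}\ge(1-D)r+X(r)-o(1)$;
\item[(S3)] $|(A_r+x)\cap Z\cap[0,r]|=o(1)$ for every $x\in X$;
\item[(S4)] $\frac1w\int_0^w\int_X|(A_r+x-h)\cap Z\cap[0,r]|\,dx\,dh=o(1)$.
\end{itemize}
\end{thm}

Property (S4) is only used to show that the relevant lengths are much larger than $n_0$.

\section{Proofs of the lower bounds}\label{s:lower}

\subsection{Two results from additive combinatorics}

Say that $B$ is \emph{$\lambda$-dense up to $n$} if $B(m)\ge\lambda m$ for $0\le m\le n$. Such sets will be found by \emph{trimming}: if $m_0$ maximises $B[m,n]-\lambda(n-m)$ over $m\le n$, then $B-m_0$ is $\lambda$-dense up to $n-m_0$.

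\begin{thm}[Mann \cite{Man}, Macbeath \cite{Mac}]\label{mann}
Let $\lambda,\mu>0$. If the elementary sets $B,B'\subset[0,\infty)$ are $\lambda$- and $\mu$-dense up to $n$, then $B+B'$ is $\min\{\lambda+\mu,1\}$-dense up to $n$. The same holds for sets of non-negative integers containing $0$, with $\#(B\cap[1,m])$, $m\in\N$, in place of $B(m)$.
\end{thm}

The second result is the arithmetic removal lemma \cite[Theorem 1.5]{Gr}. The form below follows from the one for cyclic groups by discretising on a fine grid.

\begin{thm}[Green]\label{green}
Let $B,B',Q\subset[0,1]$ be sequences of elementary sets such that $\{(b,b')\in B\times B':b+b'\in Q\}$ has area $o(1)$. Then one can remove an elementary set of measure $o(1)$ from each of them so that $(B+B')\cap Q=\emptyset$.
\end{thm}

Suppose, in addition, that $B,B'$ are $\lambda$- and $\mu$-dense up to $1$, with $\lambda,\mu$ bounded away from $0$ and $\lambda+\mu\le1$. After the removal, trimming initial segments of length $o(1)$ restores the densities up to $o(1)$. So Theorem \ref{mann} gives
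\begin{equation}\label{robust} |Q|\le1-\lambda-\mu+o(1). \end{equation}

\subsection{Proof of Theorem \ref{mainLarge}}

Apply Theorem \ref{scales} with $T=3$, and put
\[ t=1-s,\quad \zeta=0.475t,\quad h=0.7t,\quad h_1=0.78t,\quad \eta=\bar s-s. \]
Since $s$ can be taken arbitrarily close to $s_1$, it suffices to refute the counter assumption that $s\ge0.49$ and $D<1+s-\zeta$. Fix a small $\delta>0$. The constants in $O(\delta)$ depend only on $s$.

\subsubsection*{Finding a window}
Fix $\zeta<\zeta'<1+s-D$, and let $r\le1$ maximise $Z(r)-(\zeta'+\eta)r$. By (S1) and (S2), $r$ is bounded away from $0$, and $|A_r|\ge\zeta'r$. By (S3) and Theorem \ref{green}, after removing sets of measure $o(1)$ from $A=A_r$ and $Z\cap[0,r]$, their difference set meets $X$ in measure $o(1)$.

Next trim $Z$ from the right at density $\zeta+\eta$, which removes length $o(1)$. Then trim $A$ from the left at density $\zeta$. The remaining window has length bounded away from $0$. Restrict $A,Z$ to it, map it affinely onto $[0,1]$, and dilate $X,n_0,w$ by the same factor. Now
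\begin{equation}\label{loaded} A(m)\ge\zeta m,\qquad Z[1-m,1]\ge(\zeta+\eta)m,\qquad 0\le m\le1. \end{equation}
By (S1), the set $G=Z-A$ satisfies
\begin{equation}\label{Gbound} G[m,n]\le t(n-m)+\eta m+o(1),\qquad 0\le m\le n\le1. \end{equation}

\subsubsection*{Local densities}
For $0<\kappa\le1$, let
\[ H_A(p)=\inf_{0<m\le\min\{\kappa,1-p\}}\frac{A[p,p+m]}m,\qquad H_Z(q)=\inf_{0<m\le\min\{\kappa,q\}}\frac{Z[q-m,q]}m. \]
Cover $A$, up to finitely many points, by \emph{pieces} $[p_i,p_i+m_i]$, working from left to right. Here $p_i$ is where the uncovered part of $A$ begins, and $m_i$ is the largest minimiser in $H_A(p_i)$. Let $\alpha=H_A(p_i)$ on the $i$th piece, and $\alpha=0$ off the pieces. Define a function $z$ from $Z$ in the same way, from right to left. Since $\int_0^m\alpha$ is a piecewise linear interpolant of $A(m)$, and likewise for $z$, the bounds \eqref{loaded} also hold for the integrals of $\alpha$ and $z$.

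Suppose $H_A(p)\ge\lambda$. Applying Theorem \ref{mann} to $A-p$ and each reflected piece of $Z$ gives
\begin{equation}\label{pivotA} G(1-p)\ge\int_{[p,1]\cap\{z>0\}}\min\{1,z+\lambda\}. \end{equation}
Similarly, if $H_Z(q)\ge\lambda$ and $p\le q$, then
\begin{equation}\label{pivotZ} G[q-p,q]\ge\int_{[0,p]\cap\{\alpha>0\}}\min\{1,\alpha+\lambda\}. \end{equation}

\subsubsection*{Choosing $\kappa$}
Let $\kappa\le1$ be the largest number for which there are $p\le q$ with $p\le1-\delta$, $q\ge\delta$ and $H_A(p),H_Z(q)\ge h$. Small values qualify, with $p=0$ and $q=1$. Also $\kappa<1$, since otherwise Theorem \ref{mann} and \eqref{loaded} would give $G(1-p)\ge(h+\zeta)(1-p)$, contrary to \eqref{Gbound}. So no such pair has both densities strictly above $h$. I claim that
\begin{equation}\label{height} \alpha\le h_1\text{ on }[0,1-\delta],\qquad z\le h_1\text{ on }[\delta,1]. \end{equation}
Indeed, if $H_A(p')>h_1$ with $p'\le1-\delta$, then $z\le h$ on $[\max\{p',\delta\},1]$. Hence \eqref{pivotA} gives
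\[ G(1-p')\ge(1+h_1/h)\zeta(1-\delta)(1-p'). \]
This contradicts \eqref{Gbound}, because $(1+h_1/h)\zeta>1.004t$. The bound for $z$ is symmetric.

Let $N=(\{\alpha>0\}\cap[0,p])\cup(\{z>0\}\cap[p,1])$. Add \eqref{pivotA} and \eqref{pivotZ} with $\lambda=h$, and use \eqref{loaded}, \eqref{Gbound} and \eqref{height}:
\[ \zeta+\eta(1-p)+h|N|\le t+\eta(q-p)+O(\delta). \]
Therefore
\begin{equation}\label{mixed} |N|\le(t-\zeta)/h+O(\delta)=\tfrac34+O(\delta). \end{equation}

Next, $\kappa\ge\delta w$. If not, \eqref{height} shows that $g(y)=Z[y-w,y]/w$ is at most $h_1+2\delta$ on $[2\delta,1]$. By (S4), some $a\in A\cap[0,\delta]$ has $\int_{(a+X)\cap[0,1]}g=o(1)$. Thus $\zeta\le\int_0^1g+o(1)\le h_1t+O(\delta)$, which is false since $h_1<0.4$. In particular, $n_0=o(\kappa)$.

\subsubsection*{The contradiction}
By (S3), the pairs $(a,a')\in A\times Z$ with $a'-a\in X\cap[0,3\kappa]$ have area $o(\kappa)$. So, for all $y\in[\delta,1-2\delta]$ outside a set of measure $o(1)$, those pairs with $|a-y|\le3\kappa$ have area $o(\kappa^2)$. For such $y$, I claim that
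\begin{equation}\label{local} \alpha(y)+z(y+\delta\kappa)\le t+\eta+O(\delta). \end{equation}
By \eqref{height}, one may assume that both terms are at least $\delta$. Let $p'$ be the left end of the piece of $A$ containing $y$, and $q'$ the right end of the piece of $Z$ containing $y+\delta\kappa$. Put $n=q'-p'\in[\delta\kappa,(2+\delta)\kappa]$ and $m=\min\{n,\kappa\}$. Apply \eqref{robust}, rescaled to $[0,m]$, to $A-p'$, $q'-Z$ and $n-X$. This gives
\[ X[n-m,n]\le(1-\alpha(y)-z(y+\delta\kappa)+o(1))m. \]
On the other hand, $X[n-m,n]\ge sm-\eta(1+\delta)m-o(m)$ by (S1). This proves \eqref{local}.

Both terms in \eqref{local} are positive only on a set of measure at most $|N|$. Elsewhere their sum is at most $h_1$. Integrating and using \eqref{mixed},
\[ 0.95t+\eta\le|A|+|Z|\le\tfrac14h_1+\tfrac34(t+\eta)+O(\delta)=0.945t+\tfrac34\eta+O(\delta). \]
This is absurd for small $\delta$, and Theorem \ref{mainLarge} follows. \qed

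\subsection{Proof of the lower bound in Theorem \ref{mainSmall}}

Let $s$ be small, and make the counter assumption $D<\frac12+\sqrt{2s}$. Apply Theorem \ref{scales} with $T=1/s$, and put
\[ \sigma=\sqrt s,\qquad \ell=\log(1/\sigma),\qquad p=s/\bar s,\qquad \zeta=(1-p)/2. \]
Since $\bar s+p/2\ge\sqrt{2s}$, the number $\gamma=1-D+\bar s-\zeta$ is positive.

In this subsection, implicit constants are absolute, and $P\lessapprox Q$ means $P\le\ell^{C\log\ell}Q$. This factor is smaller than any fixed power of $1/\sigma$ when $s$ is small. The terms $o(1)$ tend to zero with $s$ fixed.

Let $U_r=[0,r]\setminus(A_r\cup Z)$. As $A_r$ and $Z$ are disjoint, (S2) gives
\begin{equation}\label{basic} |Z(r)-r/2|+|U_r|\lesssim\sigma r+o(1),\qquad |U_1|\le p,\qquad \bar s\lesssim\sigma\lesssim p. \end{equation}

\subsubsection*{Step 1: almost periods}
Define
\[ \phi(x)=\int_0^\infty|\chi_Z(y+|x|)-\chi_Z(y)|e^{-y}\,dy,\qquad \Phi(\kappa)=\max_{[0,\kappa]}\phi. \]
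For $x,x'\ge0$ one has $|\phi(x+x')-\phi(x)|\le e^x\phi(x')$. Consequently
\begin{equation}\label{triangle} \phi\Big(\sum x_i\Big)\lesssim\sum\phi(x_i)\qquad\text{if all }|x_i|\le10\text{ and }\Big|\sum x_i\Big|\le10. \end{equation}
(Assume that the sum is non-negative, and order the terms so that the partial sums stay in $[0,20]$.)

Let $x\in X\cap[0,10]$. By (S3), the points $y\le r-x$ with $y\notin Z$ and $y+x\in Z$ have measure at most $|U_r|+o(1)$. By \eqref{basic}, those with $y\in Z$ and $y+x\notin Z$ have the same measure up to $O(\sigma(r+1))$. Using this for integers $r\le T$ gives
\[ \phi(x)\lesssim\sigma,\qquad x\in X\cap[0,10]. \]
In the same way, (S4) provides $x\in[w,1]$ with $\phi(x-h)\lesssim\sigma$ for all $h\in[0,w]$ outside a set of measure $o(w)$. Taking differences, $\Phi(w/2)\lesssim\sigma$. On the other hand, averaging $\phi$ over $[0,C\sigma]$ and using \eqref{basic} gives $\Phi(C\sigma)\ge\frac13$.

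Let $V(\kappa)$ be the largest density of $X\cap[0,1]$ in an interval of length $\kappa$, and set $V(0)=1$. Then $V(\kappa)\ge\bar s/3$ for $\kappa\le1$.

\begin{lemma}\label{fill}
Let $0\le\kappa\le\kappa'\le1$, $k\in\N$ and $k\kappa\le1$. If $V(\kappa')>10V(\kappa)/k$, then every $y\in[0,4\kappa']$ is within $k\kappa$ of a point $y'$ with $\phi(y')\lesssim k\sigma$.
\end{lemma}

\begin{proof}
Let $I\subset[0,1]$ attain $V(\kappa')$, and put $B=(X\cap I)+[0,\kappa]$. Then $|B|\ge|X\cap I|/V(\kappa)>10\kappa'/k$. By trimming, there is $b\in B$ such that $B-b$ is $\frac1k$-dense up to $4\kappa'$. By Theorem \ref{mann}, $y$ is a sum of $k$ elements of $B-b$. Now use \eqref{triangle}.
\end{proof}

It follows that, for a suitable constant $C_0$ and $\kappa'\le1$,
\begin{equation}\label{drop} \Phi(\kappa')\ge C_0(\Phi(k\kappa)+k\sigma)\quad\Longrightarrow\quad V(\kappa')\le10V(\kappa)/k. \end{equation}
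The case $\kappa=0$ gives
\begin{equation}\label{drop0} V(\kappa')\Phi(\kappa')\lesssim\sigma. \end{equation}
Fix constants $0<c_1\ll c_2\ll c_3\ll1$, let $\kappa_i$ be minimal with $\Phi(\kappa_i)=c_i$, and put $k=\lfloor c_1/\sigma\rfloor$. Thus $w/2\le\kappa_i\lesssim\sigma$.

By (S1), $X$ meets $[py/2,y]$ whenever $w/2\le y\le1$. Subtracting such elements repeatedly gives $\Phi(k\kappa_i)\lesssim c_i+\sigma\ell/p$. If $\sigma\ell/p\le c_1$, then \eqref{drop0} and two applications of \eqref{drop} give $V(\kappa_3)\lesssim\sigma^3$. This is impossible, as $\bar s\ge\sigma^2$. Hence
\[ p\lesssim\sigma\ell\qquad\text{and}\qquad\bar s\gtrsim\sigma/\ell. \]

Write $h=\kappa_1$. By \eqref{drop} with $\kappa=h/k$ and $\kappa'=\kappa_2$, one has $V(h/k)\gtrsim1/\ell$. So $\Phi(h/k)\lesssim\sigma\ell$ by \eqref{drop0}, and therefore
\begin{equation}\label{lip} \phi(x)\lesssim\ell(\sigma+|x|/h),\qquad|x|\le10. \end{equation}
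Put $h_1=ch/\ell$, with $c>0$ small. For $0<x\le h_1$, \eqref{triangle} gives $c_1=\phi(h)\lesssim h\phi(x)/x+\Phi(h_1)$. The last term is negligible by \eqref{lip}, so
\begin{equation}\label{colip} |x|\lesssim h\phi(x),\qquad|x|\le h_1. \end{equation}

\subsubsection*{Step 2: a true period}
Apply Lemma \ref{fill} with $\kappa=h$, $\kappa'=1$ and $k$ a large multiple of $\ell$. It shows that every point of $[0,4]$ is within $C\ell h$ of $\{\phi\le C\sigma\ell\}$. So, for $\rho\ge C\sigma\ell$, the number $d(\rho)=\min\{x\ge h_1:\phi(x)\le\rho\}$ lies between $h_1$ and $C\ell^2h_1$. By pigeonholing, there is such a $\rho\lessapprox\sigma$ with $d(\ell^3\rho)>\frac23d_0$, where $d_0=d(\rho)$.

Adding multiples of $d_0$ shows that $\{\phi\le\rho'\}$, where $\rho'=C\ell^2\rho$, meets every closed interval of length $d_0$ in $[0,4]$. By \eqref{colip}, there is $\beta_0\lessapprox\sigma d_0$ such that
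\begin{equation}\label{dichotomy} \phi(x)\lesssim\rho'\quad\Longrightarrow\quad|x|\le\beta_0\ \text{ or }\ |x|>\tfrac23d_0. \end{equation}
Let $x_0=0$, and let $x_{j+1}$ be the first point of $\{\phi\le\rho'\}$ after $x_j+d_0/2$. Stop at the first $x_n\ge3$. The gaps lie in $(\frac23d_0,d_0+2\beta_0]$. By \eqref{dichotomy}, every $x\in[0,x_n+d_0/2]$ with $\phi(x)\lesssim\rho'$ is within $\beta_0$ of some $x_j$. Induction on $j$ now gives $|x_i+x_j-x_{i+j}|\le\beta_0$ for $i+j\le n$.

Put $d=x_n/n$ and $e_j=x_j-jd$. Since $|e_j+e_{n-j}|\le\beta_0$ and $|e_{2j}-2e_j|\le\beta_0$, one has $\max|e_j|\le3\beta_0$. In particular $\phi(jd)\lessapprox\sigma$ for $j\le n$. Extending a typical period of $Z\cap[0,1]$ periodically gives a $d$-periodic set $Z^0$ with
\begin{equation}\label{bohr} X\cap[0,3]\subset d\Z+[-\beta d,\beta d],\qquad(Z\triangle Z^0)(1)\le\beta. \end{equation}
Here $\beta\lessapprox\sigma$, and one may assume $\beta\ge\max\{\sigma,p,d\}$. Note also that $n_0=o(d)$.

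Let $(u,v)$ be the gap of $X$ containing $d/2$. Then $u\le\beta d$ and $v\ge(1-\beta)d$. Since $X(u)=X(v)\ge sv$, property (S1) gives the key inequality
\begin{equation}\label{uv} u\ge(p-o(1))v. \end{equation}

Choose $j\in\N$ with $\theta=ju/d\in[100\beta,101\beta]$. By (S3) and $|U_1|\le p$, the points $y\le1-ju$ with $y\notin Z$ and $y+ju\in Z$ have measure at most $jp+o(1)\le\theta d/v+o(1)$. Regard $Z^0/d$ as a subset of $\R/\Z$, and let $f$ be the moving average of its indicator function over arcs of length $\theta$. Then $f$ has total variation at most $2(d/v+0.05)\le2.2$. By \eqref{lip}, $f$ is within $L^1$-distance $\lessapprox\sigma$ of that indicator function.

The sets $\{f>\lambda\}$, $0.1\le\lambda\le0.9$, are therefore all close to $Z^0/d$, which has measure $\frac12+O(\beta)$. By the coarea formula, one of them is a single arc, and $d/v\ge\frac34$. Thus $|v-d|\le\beta d$. After enlarging $\beta\lessapprox\sigma$, one may replace $Z^0$ in \eqref{bohr} by a translate $Z^*$ of $[0,d/2)+d\Z$. Write $A^*=\R\setminus Z^*$.

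\subsubsection*{Step 3: finding a window}
By (S2) and \eqref{bohr},
\begin{equation}\label{earlier} \min\{Z(m),|A_m|\}\ge(\zeta+\gamma)m-2\beta(1-m+d)-o(1),\qquad m\le1. \end{equation}
Put $\tau=\sigma^{0.14}$, and let $r\le1$ maximise $Z(m)-(\frac12-\tau)m$. Since $Z(1)\ge\zeta$,
\[ \Sigma:=Z(r)-\zeta r\ge\tau(1-r)/2, \]
and so $1-r\lesssim\beta/\tau$ by \eqref{basic}. Write $A=A_r$ and $U=U_r$. Let $r_0\le r$ maximise $(\frac12-\tau)m-A(m)$. By \eqref{basic}, $U(r_0)\ge\tau r_0/2-o(1)$. Hence $r_0\lesssim\beta/\tau$, and the window $W=[r_0,r]$ satisfies
\begin{equation}\label{cheap} |U\cap W|\le p|W|-\gamma/2-\Sigma/2+2\beta d, \end{equation}
\begin{equation}\label{loaded2} \min\{A[r_0,r_0+m],\,Z[r-m,r]\}\ge(\tfrac12-\tau)m,\qquad m\le|W|. \end{equation}
The rest of the proof shows that \eqref{cheap} is impossible.

Let $E=W\cap((A^*\setminus A)\cup(Z^*\setminus Z))$, so that $|E|\lesssim\beta$. Let $A^*_\lambda$ be the set of points at distance at least $\lambda d$ from $Z^*$, and define $Z^*_\lambda$ analogously. Reflecting $W$ exchanges the roles of $A$ and $Z$, so the statements below have mirror images.

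\begin{lemma}\label{cost}
Let $I\subset W$ be an interval, and let $10\beta\le\lambda_0\le\lambda,\mu\le\frac14-\lambda_0$. Put $S=(Z\cap A^*_\lambda)\cup(A\cap Z^*_\mu)$. Then
\[ |(U\cap I)\setminus(A^*_{\lambda+\lambda_0}\cup Z^*_{\mu+\lambda_0})|\ge p|I|-C\frac\beta{\lambda_0}|S\cap I|-C\beta d-o(1). \]
\end{lemma}

\begin{proof}
Consider a boundary point with $A^*$ on its left. On its two sides, choose intervals of length $u$ in $A^*_\lambda\setminus A^*_{\lambda+\lambda_0}$ and $Z^*_\mu\setminus Z^*_{\mu+\lambda_0}$, and repeat them $d$-periodically. Follow the progressions $y,y+u,\dots$ from the first interval to the second. They are disjoint, and those contained in $I$ have starting points of measure at least $u|I|/d-2u$. A progression whose endpoints avoid $S$ either meets $U$ or has a step from $A$ to $Z$. By (S3), the latter accounts for measure $o(1)$. Averaging over the positions of the two intervals, the progressions with an endpoint in $S$ can be taken to account for measure $\lesssim(\beta/\lambda_0)|S\cap I|$.

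If $v\ge d$, the lemma now follows from \eqref{uv}. Otherwise put $e=d-v\le\beta d$. Modulo $d$, a step of length $v$ is a step of length $e$ to the left. Repeat the argument at the other boundary point, with step $v$ and intervals of length $e$. These progressions are disjoint from the earlier ones. Each has at most $d/e$ steps, so those contained in $I$ have starting points of measure at least $e|I|/d-3d$. Multiply this second estimate by $p\le1$ and add it to the first. By \eqref{uv}, $u+pe\ge(p-o(1))d$.
\end{proof}

\begin{lemma}\label{expand}
Let $k\in\N$ with $k\beta\le\frac1{10}$, and let $m\ge d$. Let $I$ be an interval with $I^-=I-[0,m]\subset W$ and $|E\cap A^*\cap I^-|\le\sigma^{0.01}(k\sigma)^3m$. Then, for $\lambda>0$,
\[ |E\cap I\cap A^*_{\lambda+3k\beta}|\le6k|U\cap I^-\cap A^*_\lambda|+o(1). \]
\end{lemma}

\begin{proof}
Let $H$ be the set of sums of $3k$ elements of $X$. I first show that $H(m)\gtrapprox(k\sigma)^3m$.

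The set $X_0=X\cap[0,u]$ has measure $\gtrsim\sigma^2d$, and $u\gtrsim\sigma d$. By trimming and Theorem \ref{mann}, its $k$-fold sumset meets an interval of length $u$ in measure $\gtrsim k\sigma^2d$. Adding $0,u,\dots,ku$, the $2k$-fold sumset $B\subset[0,d/5]$ has $|B|\gtrsim(k\sigma)^2d$.

The integers $j$ for which $X$ meets $[(j-\beta)d,(j+\beta)d]$ include $0$ and $1$. By (S1), they are $s/(4\beta)$-dense up to $1/d$. By Theorem \ref{mann}, $H\cap[0,m]$ contains $\gtrapprox k\sigma m/d$ disjoint translates of $B$, as required.

Let $y\in E\cap I\cap A^*_{\lambda+3k\beta}$, so $y\notin A$. Each $x\in H\cap[0,m]$ gives a chain of $3k$ steps from $y-x$ to $y$, which stays in $I^-\cap A^*_\lambda$ by \eqref{bohr}. By hypothesis, $y-x\in A$ for at least half of these $x$. The chain then meets $U$ or has a step from $A$ to $Z$. For fixed $x$, this happens for a set of $y$ of measure at most $3k|U\cap I^-\cap A^*_\lambda|+o(1)$. Average over $x$.
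\end{proof}

\subsubsection*{Step 4: the ends of the window}
By (S3) and Fubini, all $y\in Z\cap W$ outside a set of measure $o(1)$ satisfy $|(y-X)\cap A|=o(1)$. Call such points \emph{typical}. A typical $y\in Z\cap A^*_{\lambda+\beta}$ satisfies
\begin{equation}\label{stray} |E\cap A^*_\lambda\cap(y-X)\cap[y-m,y]|\ge sm-o(1),\qquad m\le y-r_0. \end{equation}

Take $\lambda=\mu=\lambda_0=\sigma^{0.15}$ in Lemma \ref{cost}. Together with \eqref{cheap}, it gives $|U\cap W\cap A^*_{2\lambda}|\lesssim\beta^2/\lambda$. Let $I$ be the last three quarters of $W$. Lemma \ref{expand}, with $k=\lfloor\sigma^{-0.7}\rfloor$ and $m=|W|/4$, gives $|E\cap I\cap A^*_{3\lambda}|\lessapprox\sigma^{1.15}$.

Points $y$ which are $3\beta d$-separated modulo $d$ give disjoint sets in \eqref{stray}. So, modulo $d$, the typical points of $Z\cap A^*_{4\lambda}$ in the right half of $W$ lie in a set of measure $\lessapprox\beta d\sigma^{1.15}/s\lessapprox\sigma^{0.15}d$. Therefore every interval $J$ in the right half of $W$ satisfies
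\begin{equation}\label{right} |Z\cap A^*\cap J|\le\tau(|J|+d)+o(1). \end{equation}

This has two consequences. First, the mirror image of \eqref{right}, combined with \eqref{loaded2} and $|E|\lesssim\beta$, gives
\begin{equation}\label{initial} (E\cap A^*)[r_0,r_0+m]\le2\tau m+2d+o(1),\qquad m\le|W|. \end{equation}
Second, let $[r_1,r_2)\subset[r-2d,r]$ be a component of $A^*$. By \eqref{loaded2} and \eqref{right},
\[ Z(r)\ge Z(r_2)-2\tau d+(\tfrac12-\tau)(r-r_1)-o(1). \]
Using \eqref{earlier} at $r_2$, one finds $\Sigma\ge d/5-2\beta(1-r)-o(1)$. Since $1-r\le2\Sigma/\tau$, it follows that $\Sigma\ge d/10-o(1)$. So \eqref{cheap} improves to
\begin{equation}\label{cheaper} |U\cap W|\le p|W|-\gamma/3-d/30. \end{equation}

\subsubsection*{Step 5: the contradiction}
Put $k=\lfloor\sigma^{-0.96}\rfloor$, $\lambda_0=10^{-3}$, $A^j=A^*_{j\lambda_0}$ and $Z^j=Z^*_{j\lambda_0}$. Let $I$ be an initial segment of $W$, and split it into the intervals $[r_0+2m,r_0+4m]$, where $4m=2^{-i}|I|$. By \eqref{initial}, Lemma \ref{expand} applies to those with $m\ge\max\{d/\tau,\delta\}$, where $\delta\to0$ slowly. The others meet $E\cap A^*$ in total measure $O(d)+o(1)$. Thus
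\begin{equation}\label{hardy} |E\cap I\cap A^{j+1}|\lesssim k|U\cap I\cap A^j|+d+o(1). \end{equation}

Let $G_j=|E\cap(A^j\cup Z^j)|$. By Lemma \ref{cost} and \eqref{cheaper},
\[ |U\cap W\cap(A^{j+1}\cup Z^{j+1})|\lesssim\beta(G_j+d)+o(1). \]
With \eqref{hardy} and its mirror image, this gives $G_{j+2}\le\sigma^{0.03}G_j+Cd+o(1)$. After $100$ iterations, $G_{201}\lesssim\sigma^3+d$. If $d\ge\sigma^3$, another application of Lemma \ref{cost} yields
\begin{equation}\label{goal} |U\cap W|\ge p|W|-C\beta d-o(1). \end{equation}

Suppose instead that $d<\sigma^3$, and let $W_-$ be the left half of $W$. Now $G_{201}$ is much smaller than $s$, so the mirror image of \eqref{stray} gives $|A\cap Z^{202}\cap W_-|=o(1)$. Let $q$ be the last point of $W_-$ with $U[r_0,q]\ge p(q-r_0)$, and put $J=W_-\cap(q,\infty)$. For $y\in J$, the interval $[r_0,y]$ meets $U$ in density less than $p$. So the iteration can be repeated on it, keeping $\mu=202\lambda_0$ fixed in Lemma \ref{cost}. The result is
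\begin{equation}\label{inner} (E\cap A^{201})[r_0,y]\le\sigma^3(y-r_0)+Cd+o(1),\qquad y\in J. \end{equation}
Comparing with \eqref{stray}, all typical points of $Z\cap A^{202}\cap J$ lie within $Cd/s+o(1)$ of $r_0$. By \eqref{inner} again, $|Z\cap A^{202}\cap J|\lesssim d+o(1)$. Lemma \ref{cost} on $J$, and the choice of $q$, give $|U\cap W_-|\ge p|W_-|-C\beta d-o(1)$. The right half of $W$ is symmetric, so \eqref{goal} holds in this case too.

Since \eqref{goal} contradicts \eqref{cheaper}, one has $D\ge\frac12+\sqrt{2s}$. Letting $s\nearrow s_1$ completes the proof. \qed

\section{A sumset relation between scales}\label{s:scales}

This section proves Theorem \ref{scales}, starting from the random variables of Lemma \ref{random}. Here $z_k=2^{-k}\lfloor2^kz\rfloor$ for real $z$, and $y^i=ax_i+b$.

\subsection{Information}

For a discrete random variable $U$, let $\iota(U\mid V)$ be minus the logarithm of the conditional probability, given $V$, of the value taken by $U$. It obeys the chain rule. If $q(\cdot\mid V)$ is any probability vector determined by $V$, then Markov's inequality gives
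\begin{equation}\label{predict} \PP\{\iota(U\mid V)>-\log q(U\mid V)+\lambda\}\le2^{-\lambda}. \end{equation}
In this section, $O(Q)$ and $o(Q)$ may denote random variables whose mean absolute value has that size. By \eqref{predict}, a variable with $Q$ possible values has information at most $\log Q+O(1)$, and extra conditioning increases information by at most $O(1)$. Hence
\begin{equation}\label{monotone} \iota(U'\mid V')\le\iota(U\mid V)+O(1) \end{equation}
whenever, up to boundedly many choices, $V'$ determines $V$ and $(U,V')$ determines $U'$.

Let $\iota'$ be information with respect to $\PP'=\PP(\cdot\mid E)$, for an event $E$. If $V_j=(V_0,U_1,\dots,U_j)$, then
\begin{equation}\label{compare} \EE'\sum_{j=1}^l|\iota(U_j\mid V_{j-1})-\iota'(U_j\mid V_{j-1})|\lesssim l+\log(1/\PP(E)). \end{equation}
Indeed, the $j$th difference is $\log\PP(E\mid V_j)-\log\PP(E\mid V_{j-1})$. These telescope to a sum whose $\PP'$-mean is at most $\log(1/\PP(E))$, and their negative parts have bounded means by \eqref{predict}.

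\subsection{The three sets}

Let $R$ be a large power of $4$, and let $M$ be the largest power of $16$ below $\log\log\log R$. Put $\epsilon=M^{-1/4}$ and $\Delta=R/\sqrt M$. The letters $i,j,k,h$ now denote multiples of $M$ in $[0,R]$. Define
\[ \xi(n)=\iota(x_n\mid a,b),\qquad\calT^i_k=(x_i,\,a_{\max\{k-i,\Delta\}+M},\,y^i_k),\quad k\ge i. \]
For $r\le R$ such that $r/R$ is a fixed dyadic rational, set
\begin{align*}
\mathbf X&=\{i<R:\iota(x_{i+M}\mid x_i,a,b)\ge2\epsilon M\},\\
\mathbf A_r&=\{j<r:\iota(a_{j+M}\mid a_j,x_r,y_r)\ge2\epsilon M\},\\
\mathbf Z&=\{k<R:\iota(y^i_{k+M}\mid\calT^i_k)\le(1-2\epsilon)M\text{ for all }i\in\Delta\Z\cap[0,k]\}.
\end{align*}
Let $n$ be a power of $4$ with $(\log R)^{1/4}\le n\le R$, and let $M\le h\le\sqrt{\log n}$. Consider the random variables
\begin{align*}
W_1(n)&=\frac1n\sum_{i<n}(\iota(x_{i+M}\mid x_i,a,b)-M)_+,\\
W_2&=\frac1R\big((1-D)r+\xi(r)-M\min\{\#\mathbf A_r,\#(\mathbf Z\cap[0,r))\}\big)_+,\\
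W_3(n,h)&=\frac{M^2}{nR}\#\{(i,j)\in\mathbf X\times\mathbf A_r:i<n,\ i+j\le r,\ i+j-h\in\mathbf Z\}.
\end{align*}

\begin{proposition}\label{prop}
As $R\to\infty$, these variables have conditional expectation $o(1)$ given any event $E$ with $\PP(E)\ge(\log R)^{-3}$, uniformly in $E,n,h$.
\end{proposition}

Throughout the proof, probabilities and means refer to $\PP'=\PP(\cdot\mid E)$. The claim for $W_1$ follows from \eqref{compare} and $\iota'(x_{i+M}\mid x_i,a,b)\le M+O(1)$.

\subsection{The sets are large}

By Lemma \ref{random}, $\iota'(x_r,y_r)\le Dr+O(1)$ and $\iota'(a_r,b_r)\ge r-o(R)$. By \eqref{compare}, $\iota'(x_r\mid a,b)=\xi(r)+o(R)$. Since $(a_r,x_r,y_r)$ determines $b_r$ up to boundedly many choices,
\[ \iota'(a_r\mid x_r,y_r)\ge(1-D)r+\xi(r)-o(R). \]
Expand the left side by the chain rule into terms of size at most $M+O(1)$, and use \eqref{compare}. This gives the required bound for $\#\mathbf A_r$.

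For $\mathbf Z$, write $\iota_k(i)=\iota'(y^i_{k+M}\mid\calT^i_k)$. Fix $i\le i'$, and put $g(k)=\iota'(x_{i'}\mid\calT^i_k)$. For $k\ge i'$, the chain rule and \eqref{monotone} give
\begin{align*}
\iota_k(i)&=\iota'(y^i_{k+M}\mid\calT^i_k,x_{i'})+g(k)-\iota'(x_{i'}\mid\calT^i_k,y^i_{k+M})\\
&\le\iota_k(i')+g(k)-g(k+M)+O(1),
\end{align*}
because $(\calT^i_k,x_{i'})$ determines $y^{i'}-y^i=a(x_{i'}-x_i)$ to within $2^{-k-M}$. Also $g(k)-g(k+M)\ge-O(1)$. Hence
\begin{equation}\label{transfer} \sum_{i'\le k<r}(\iota_k(i)-\iota_k(i'))_+\le g(i')-g(r)+O(R/M). \end{equation}

Now let $i<i'\le r$ be consecutive multiples of $\Delta$. Then
\[ \sum_{i\le k<i'}\iota_k(i)+g(i')=\iota'(\calT^i_{i'},x_{i'})-\iota'(\calT^i_i)\le\iota'(\calT^{i'}_{i'})-\iota'(\calT^i_i)+O(1), \]
and $g(r)\ge\iota'(x_{i'}\mid x_i,a,b)-O(1)$. Sum these estimates and \eqref{transfer} over the at most $\sqrt M$ such pairs:
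\[ \sum_{k<r}\max_{i\in\Delta\Z\cap[0,k]}\iota_k(i)\le\iota'(\calT^r_r)-\xi(r)+o(R)\le Dr-\xi(r)+o(R). \]
By \eqref{compare}, replacing $\iota'$ by $\iota$ changes the left side by $O(R/\sqrt M)$. Each $k\notin\mathbf Z$ then contributes at least $(1-2\epsilon)M$. The claim for $W_2$ follows.

\subsection{A commutator argument}

It remains to treat $W_3$. One may assume $j\ge3\Delta$. Below, ``on average'' refers to summing over the pairs $(i,j)$ with $i<n$ and $i+j\le r$, and dividing by $nR/M^2$. Put
\[ k=i+j-h,\qquad N=3\lceil\sqrt{\log n}\rceil,\qquad l=i+j-N, \]
and let $i^*$ be the least multiple of $\sqrt n$ exceeding $i$. Let $\gamma_m$ be the value at time $4^{-m}$ of a Brownian motion independent of $(a,b,x)$. Define
\[ \calG_j=(x_i,a_j,y^i+\gamma_{i+j-N}),\qquad\bar x=x_{i^*}-x_i,\qquad\bar a=a_{j+N}-a_j, \]
\[ V_0=y^i+\gamma_{k+M},\qquad V=V_0+\bar a\bar x. \]

\subsubsection*{Localising the three conditions}
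Outside an event of average probability $o(1)$, the conditions $i\in\mathbf X$, $j\in\mathbf A_r$, $k\in\mathbf Z$ imply
\begin{equation}\label{three} \iota'(x_{i+M}\mid\calG_j)\ge\epsilon M,\quad\iota'(a_{j+M}\mid\calG_j)\ge\epsilon M,\quad\iota_k(i^*)\le(1-\epsilon)M. \end{equation}
To see this, first pass from $\iota$ to $\iota'$. By \eqref{compare}, the average error is $O(\sqrt M)=o(\epsilon M)$. The first inequality then follows from \eqref{predict}, since $\calG_j$ is a function of $(x_i,a,b)$ and independent noise.

For the second, replace $y^i$ in $\calG_j$ by $y_r-a_j(x_r-x_i)=y^i+O(2^{-i-j})$. This changes the law of $(a,b,x,\calG_j)$ by $O(2^{-N})$ in total variation. It also makes $\calG_j$ a function of $(a_j,x_r,y_r)$ and noise, so \eqref{predict} applies again.

For the third, let $i'$ be the least multiple of $\Delta$ with $i'\ge i^*$, and apply \eqref{transfer} to $i^*\le i'$. Here $i'\le k$ and $g(i')\le\Delta+O(1)$, so the average error is again $O(\sqrt M)$.

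\subsubsection*{Two independence statements}
Write $I$ for mutual information and $H$ for Shannon entropy. By the Markov property of the noise,
\[ I(\bar x;(\bar a,V_0)\mid\calG_j)\le H(\bar x\mid\calG_j)-H(\bar x\mid\calG_{j+N}). \]
For fixed $i$, the sum over $j$ is at most $N\sqrt n$. So the average is at most $NM/\sqrt n$.

Next fix $i^*$ and $k$, and hence $l$. Put $Y=y^{i^*}+\gamma_{k+M}$ and $Y'=y^{i^*}+\gamma_l$. By the chain rule,
\[ \sum_jI(\bar a;Y\mid x_{i^*},a_j,Y')\le N\cdot I((a,b);Y\mid x_{i^*},Y')\le N(k+M-l)\le N^2. \]
The middle bound compares the differential entropy of $Y-Y'$ with that of $\gamma_{k+M}$ given $\gamma_l$. So the average of the summand is at most $N^2M/\sqrt n$. Moreover,
\[ Y-a_j\bar x=V+O(2^{-N-k-M}),\qquad Y'-a_j\bar x=y^i+\gamma_l+O(2^{-N-l}). \]
These errors are bounded functions of $(a,x)$, and dropping them changes the joint law with $(a,b,x)$ by $O(2^{-N})$.

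By Pinsker's inequality, the following statements hold up to a total variation error $\varrho=\varrho(i,j)$, whose average is $O(2^{-N})$:
\begin{itemize}
\item given $\calG_j$, the variable $\bar x$ is independent of $(\bar a,V_0)$;
\item given $(\calG_j,\bar x)$, the variable $\bar a$ is independent of $V$.
\end{itemize}

\subsubsection*{Invariance}
Condition on $\calG_j$. Let $\lambda_{\bar a}$ be the law of $V_0$ given $\bar a$, and $\theta_{\bar x}$ the law of $V$ given $\bar x$. Write $\theta+\tau$ for a translate of a measure $\theta$. Let $\alpha,\alpha'$ have the law of $\bar a$, and $\chi,\chi'$ the law of $\bar x$, all four being conditionally independent. The two statements give $\EE'\|(\lambda_\alpha+\alpha\chi)-\theta_\chi\|\lesssim\varrho$. Using this for $(\alpha,\chi)$, $(\alpha,\chi')$, $(\alpha',\chi')$ and $(\alpha',\chi)$ in turn,
\begin{equation}\label{commutator} \EE'\|\theta_\chi-(\theta_\chi+\tau)\|\lesssim\varrho,\qquad\tau=(\alpha-\alpha')(\chi-\chi'). \end{equation}

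Call a value of $\calG_j$ \emph{spread} if each of the first two events in \eqref{three} has conditional probability at least $1/M$. The other values contribute at most $1/M$ to the probability of \eqref{three}. For a spread value, mass $1/M$ of $\chi'$ lies in dyadic intervals of length $2^{-i-M}$ and mass at most $2^{-\epsilon M}$. So, whatever $\chi$ is, $|\chi-\chi'|\ge2^{-i-M}$ with probability at least $1/(2M)$. The same reasoning applies to $\alpha,\alpha'$. By \eqref{commutator}, one can therefore choose $\tau=\tau(\calG_j,\bar x)$ with
\[ 2^{-k-h-2M}\le|\tau|\le2^{-k-M},\qquad\EE'\big[\|\theta_{\bar x}-(\theta_{\bar x}+\tau)\|;\ \calG_j\text{ spread}\big]\lesssim M^2\varrho. \]

The third event in \eqref{three} places $y^{i^*}$ in a union of dyadic intervals of length $2^{-k-M}$. This union is determined by $(x_{i^*},a_j)$, and fills a proportion at most $2^{-\epsilon M}$ of each dyadic interval of length $2^{-k}$. Translate it by $-a_j\bar x$, and let $S$ be the $M2^{-k-M}$-neighbourhood of the result. Up to probability $o(1)$, the third event implies $V\in S$.

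A progression with step $\tau$ and $\lceil2^{-k}/|\tau|\rceil$ terms has a proportion $O(M2^{-\epsilon M})$ of its terms in $S$. Averaging over these translates,
\[ \theta_{\bar x}(S)\lesssim M2^{-\epsilon M}+2^{h+2M}\|\theta_{\bar x}-(\theta_{\bar x}+\tau)\|. \]
So the average probability of \eqref{three} is $o(1)+O(M^22^{h+2M-N})=o(1)$. This proves Proposition \ref{prop}. \qed

\subsection{Concluding the proof of Theorem \ref{scales}}

If $\EE[W\mid E]\le\delta$ for all events $E$ with $\PP(E)\ge(\log R)^{-3}$, then $\PP\{W>\delta\}<(\log R)^{-3}$. This bound is summable over all pairs $(R,n)$. So, almost surely, the following quantities tend to zero as $R\to\infty$:
\begin{itemize}
\item $\max_nW_1(n)$ and $W_2$;
\item $\max_n\sum_{M\le h\le4M}W_3(n,h)$;
\item the average of $W_3(R,h)$ over $h$.
\end{itemize}
Fix an outcome where this holds for every dyadic rational $r/R$. By diagonalisation, it still holds after summing over $r$ in a grid of mesh $o(R)$.

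Let $\delta\to0$ bound the second quantity, summed over the grid. Delete from $\mathbf X$ each $i$ which occurs in more than $\sqrt\delta R/M$ of the pairs counted there. This removes at most $\sqrt\delta n/M$ elements below each $n$. Now set
\[ X=\bigcup_{i\in\mathbf X}\big[i,i+\min\{M,\iota(x_{i+M}\mid x_i,a,b)\}\big], \]
\[ A_r=\mathbf A_r+[0,M],\qquad Z=\mathbf Z+[3M,4M]. \]
For $r$ outside the grid, use the next grid point and intersect with $[0,r]$. Then $X(n)=\xi(n)+o(n)$, uniformly for integers $(\log R)^{1/4}\le n\le R$.

Let $\bar s=\limsup\xi(n)/n$, and recall that $\xi(n)\ge s_2n-C$. Choose $n^*\to\infty$ with $\xi(n^*)/n^*\to\bar s$, and take $R\in[2Tn^*,8Tn^*)$. Put $n_0=(\log R)^{1/3}$ and $w=\frac12\sqrt{\log R}$. Translate $X$ by $-\min X$ and $A_r$ by $\min X=o(n_0)$. Intersect $A_r$ with $[0,r]\setminus Z$, which removes measure $o(R)$ because now $0\in X$. Finally, divide all lengths by $n^*$ and restrict to $[0,T]$.

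Property (S1) is now clear, and (S2) follows from the bound for $W_2$. If points of the blocks $i$ and $j$ have sum in the block $k$ shifted by $h'\in[0,w]$, then $M+h'\le i+j-k\le4M+h'$. So (S3) and (S4) follow from the two bounds for $W_3$. \qed

\section{Examples}\label{s:ex}

For $B\subset[0,\infty)$, let $\calC(B)$ be the set of sums $\sum_{n\in B\cap\N}e_n2^{-n}$ with $e_n\in\{0,1\}$. Call a subset of $[0,r]$ \emph{coarse} if it is a union of $o(r/\log r)$ intervals as $r\to\infty$.

\begin{lemma}\label{digits}
Let $X,A,Y\subset[0,\infty)$ have coarse intersections with $[0,r]$, and assume
\[ X(r)\ge sr-o(r),\qquad A(r)+Y(r)\ge r-o(r),\qquad\limsup Y(r)/r<1. \]
Assume that $[0,r]\cap\big(Y\cup((A\cap[r/\log r,r])+X)\big)$ is contained in a coarse set $Y_r$ of measure $Y(r)+o(r)$. Then there is a compact Furstenberg $s$-set $K$ with
\[ \Bd K\le\limsup_{r\to\infty}\frac{X(r)+Y(r)}r. \]
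\end{lemma}

\begin{proof}
Add a set of integers of density zero to $Y$, obtaining $Y'$, so that the natural measure on $\calC(A)\times\calC(Y')$ gives squares of side $2^{-r}$ mass $\lesssim2^{-r-\sqrt r}$. This measure has finite $1$-energy. By the projection theorem \cite[Theorem 9.7]{Mat}, there is $x_0<-1$ such that $x_0\calC(A)+\calC(Y')$ has positive length. Put
\[ K_0=\{(x,ax+b):x\in\calC(X),\ a\in\calC(A),\ b\in\calC(Y')\}. \]
The map $(x,y)\mapsto(1,y)/(x-x_0)$ is bi-Lipschitz on $K_0$, and sends the line $y=ax+b$ to a line of slope $ax_0+b$. Since $\Hd\calC(X)\ge s$, the image $K$ of $K_0$ is a Furstenberg $s$-set.

To cover $K_0$ at scale $2^{-r}$, fix the first $r$ digits of $x$, the first $r/\log r$ digits of $a$, and the added digits of $b$ up to place $r$. There are $2^{X(r)+o(r)}$ choices. Then $ax+b$ equals a constant plus $\sum_{n\in Y_r}c_n2^{-n}+O(r2^{-r})$, with integers $0\le c_n\le r$. The non-zero binary digits of this sum lie within $O(\log r)$ places of $Y_r$. As $Y_r$ is coarse, the sum takes at most $2^{Y(r)+o(r)}$ values.
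\end{proof}

\subsection{The upper bound in Theorem \ref{mainSmall}}

Let $p=\sqrt{2s}<1$ and $\ell_k=2^{4^k}$, and let $\theta_k(r)$ be the fractional part of $r/\ell_k$. For $\ell_k\le r<\ell_{k+1}$, $k\ge1$, put $r$ in $X$ if either
\[ r<\ell_k^3,\ \ \theta_{k-1}\le p/2,\ \ \theta_k\le p,\qquad\text{or}\qquad\ell_k^3\le r\le p\ell_{k+1},\ \ \theta_k\le p/2. \]
Since $s=p^2/2$, one has $sr-o(r)\le X(r)\le pr/2+o(r)$. Moreover, $X(r)=sr+o(r)$ for $\ell_k^2\le r\le\ell_k^3$.

The equation
\begin{equation}\label{curve} \alpha\alpha'+\min\{1,\alpha+p\}\min\{1,\alpha'+p\}=1 \end{equation}
defines an arc in $[0,1]^2$ from $(\frac{1-p}2,1)$ to $(1,\frac{1-p}2)$. The second product is at most $p+\alpha\alpha'/(1-p)$. So, on this arc, $\alpha\alpha'\ge(1-p)^2/2=\frac12-p+s$.

As $r$ runs from $\ell_k^2$ to $\ell_k^{5/2}$, let $(\alpha,\alpha')$ traverse the arc with $\alpha$ affine in $\log r$. Keep it at the corresponding endpoints on the rest of $[\ell_k,\ell_{k+1})$. On this interval, define
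\[ A=\{\theta_{k-1}\le\alpha,\ \theta_k\le\alpha'\},\qquad Y=\{\theta_{k-1}\le\alpha+p,\ \theta_k\le\alpha'+p\}. \]
The patterns for consecutive $k$ match, and $A(r)+Y(r)=r+o(r)$ by \eqref{curve}.

Every $x\in X$ below $\ell_{k+1}$ has $\theta_k(x)\le p$, and those below $\ell_k^3$ also have $\theta_{k-1}(x)\le p$. Beyond $\ell_k^{5/2}$, the sets $A,Y$ do not involve $\theta_{k-1}$. Finally, $(\alpha,\alpha')$ varies by $o(1)$ when $r$ is divided by $\log r$. So Lemma \ref{digits} applies.

For $\ell_k^2\le r\le\ell_k^3$, one has $Y(r)\le(\frac12+p-s)r+o(r)$. For all other $r$, one has $Y(r)=(1+p)r/2+o(r)$. In both cases $X(r)+Y(r)\le(\frac12+p)r+o(r)$, as required. \qed

\subsection{Proof of Theorem \ref{mainExample}}

Put $\alpha=(1-2^{-1/2})(1-s)$ and $z=1-s-2\alpha$. Define $2$-periodic sets $A_t,X_t$, $0\le t\le1$, by listing one period. During the first half of the time, let $e$ increase linearly from $0$ to $\alpha$, and set
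\[ A_t=[0,\alpha+e]\cup[1,1+\alpha-e],\qquad X_t=[0,s]\cup[1,1+s]. \]
During the second half, let $c$ decrease linearly from $1$ to $s$, and set
\[ A_t=[0,2\alpha],\qquad X_t=[0,s]\cup[c,c+s]. \]
These sets have densities $\alpha$ and $s$, and $A_t+X_t$ has density at most $1-z$. Choose $e_t\ge0$ so that $Y_t=A_t+X_t+[0,e_t]$ has density exactly $1-z$. The sets $X_t,Y_t$ vary continuously, and the triple at $t=1$ is the triple at $t=0$ dilated by $2$.

For large $r$, write $\sqrt{\log r}=k+t$ with $k\in\N$ and $0\le t<1$. Let $S$ be the set of $r$ for which $(\log r)^{5/4}$ has fractional part at most $z/(\alpha+z)$. Define
\[ X=\{r:r\in2^kX_t\},\qquad A=\{r\in S:r\in2^kA_t\},\qquad Y=S\cup\{r:r\in2^kY_t\}. \]
These sets are coarse, with densities $s$, $\zeta$ and $1-\zeta$, where
\[ \zeta=\frac{\alpha z}{\alpha+z}=(3-2\sqrt2)(1-s). \]

Let $a\in A\cap[r/\log r,r]$ and $x\in X$, with $a+x\le r$. If $x\le r/\log^2r$, then $a+x$ lies in the $(r/\log^2r)$-neighbourhood of $S\cap[0,r]$, which exceeds this set by measure $o(r)$. Otherwise $a$, $x$ and $a+x$ all lie in $[r/\log^2r,r]$, where $k+t$ varies by $o(1)$. Then $a+x$ is within $o(2^k)$ of $2^kY_t$. So Lemma \ref{digits} applies, and gives $\DD(s)\le1+s-\zeta$. \qed

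\end{document}
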